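\documentclass[a4paper,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Int}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\hK}{\widehat{\mathbb{K}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Sch}{\mathbf{Sch}}
\newcommand{\Biv}{\mathbf{Biv}}
\newcommand{\Test}{\mathbf{Test}}
\newcommand{\Frob}{\mathfrak{F}}
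\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\gp}{\mathrm{gp}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\KTh}{K}
\DeclareMathOperator{\HF}{H}
\DeclareMathOperator{\RG}{R\Gamma}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\CC}{CC}

\begin{document}

\title[Noncommutative $\eps$-factors]{Noncommutative $\eps$-factors for varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct characteristic cycles and local $\eps$-factors of adic
sheaves as morphisms of $\KTh$-theory spectra, completed away from the
characteristic, and prove a product formula in every dimension. The
coefficient ring need not be commutative. Away from the characteristic,
this answers a question of Beilinson.
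\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth proper scheme over a finite field $\FF$ of
characteristic $p$, and let $\cF$ be an $\ell$-adic sheaf on $X$, with
$\ell\neq p$. Two invariants enter the functional equation of the
$L$-function of $\cF$. One is the Euler characteristic. The other is
$$
\eps(X,\cF)=\prod_{i}\det\bigl(-\Frob_\FF\colon
\HF^i(\overline X,\cF)\bigr)^{(-1)^{i+1}},
$$
where $\Frob_\FF$ is the geometric Frobenius. On a curve, a nonzero
meromorphic $1$-form splits both into local contributions. For the first
this is the Grothendieck--Ogg--Shafarevich formula, and for the second it
is Laumon's product formula \cite[3.2.1.1]{Lau}.

Witte \cite{Wit} extended the $L$-function and the Grothendieck trace
formula to coefficients in any adic $\Int_\ell$-algebra $\Lambda$. This
means that the quotients $\Lambda/J^n$ by the powers of the Jacobson
radical are finite and have limit $\Lambda$. The two invariants then
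become classes in $\KTh_0(\Lambda)$ and $\KTh_1(\Lambda)$. Both can be
read off from one object: the point $[\RG(\overline X,\cF)]$ of the
$\KTh$-theory spectrum $\KK(\Lambda)$, together with its Galois action.

For constructible sheaves on a compact real analytic manifold, Beilinson
\cite{Bei07} proved that this point is itself local. It is the
intersection of the zero section with a cycle on the singular support
that has coefficients in $\KK(\Lambda)$. Moreover, a $1$-form that avoids
the singular support outside a closed set $Y$ identifies it with a sum of
$\eps$-factors attached to the components of $Y$. In
\cite[\S0.2]{Bei07} he asked for $\ell$-adic and de Rham counterparts,
and noted that the $\ell$-adic problem was not understood even for
determinant lines on curves. De Rham versions were given by Patel
\cite{Pat} and Groechenig \cite{Gro}.

We solve the $\ell$-adic problem after completion away from $p$. Let $k$
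be a field of characteristic $p$ and of finite cohomological dimension,
for example a finite or an algebraically closed field. Let
$\cO=\Int_\ell[\zeta]$, with $\zeta\in\overline{\mathbb{Q}}_\ell$ a
primitive $p$-th root of unity; it plays the role of the additive
character in the classical theory. We write $\hK$ for the constant
\'etale sheaf $\KK(\Lambda)$, completed away from $p$. Thus
$\Gamma(k,\hK)$ is the spectrum of its Galois homotopy fixed points. For
smooth $a\colon X\to\Spec k$ we put $\omega_X=a^!\hK$. If $S\subset T^*X$
is closed and conical, $\D_S(X,\Lambda)$ denotes the category of perfect
complexes of adic sheaves that are micro-supported on $S$.

\begin{thm}\label{thm:intro}
Let $\Lambda$ be an adic $\cO$-algebra and $X$ a smooth separated
$k$-scheme of finite type. There is a canonical morphism of spectra
$$
\CC\colon\KK(\D_S(X,\Lambda))\to\Gamma_S(T^*X,\omega_X)
$$
that commutes with \'etale pullback and proper direct image. Suppose that
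$X$ is proper. Then the following hold as identities of morphisms of
spectra with values in $\Gamma(k,\hK)$.
\begin{enumerate}
\item $[\RG(\overline X,\cF)]$ is the intersection of $\CC(\cF)$ with the
zero section.
\item Let $Y=\coprod_\alpha Y_\alpha$ be a finite disjoint union of
closed subsets, and let $\nu$ be a $1$-form on $X\setminus Y$ that does
not meet $S$. Then
$$
[\RG(\overline X,\cF)]\simeq\sum_\alpha\eps_{\nu,Y_\alpha}(\cF),
$$
where $\eps_{\nu,Y_\alpha}(\cF)$ depends only on the restrictions of
$\cF$ and $\nu$ to an \'etale neighbourhood of $Y_\alpha$.
\end{enumerate}
\end{thm}

At an isolated characteristic point of a function $f$, the factor for
$\nu=df$ is given by the nearby cycles that Laumon uses to describe the
classical local constants (Proposition~\ref{prop:Milnor}). Over a finite
field we obtain a product formula for $\eps(X,\cF)$ in $\KTh_1(\Lambda)$
modulo a finite $p$-group (Corollary~\ref{cor:finite}). We prove nothing
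about this $p$-group; see Remark~\ref{rem:p}.

The earlier $\ell$-adic results in higher dimension are equalities of
numbers, cycle classes or characters, with commutative coefficients.
Beilinson \cite{Bei16} defined the singular support and showed that it
has the dimension of $X$. Saito \cite{Sai} constructed the characteristic
cycle and proved the index formula for the Euler characteristic. Abe
\cite{AbeI,AbeII} proved its compatibility with proper direct images
after inverting $p$. Takeuchi \cite{Tak} refined the cycle so that it
computes the determinant of cohomology modulo all roots of unity.
Umezaki, Yang and Zhao \cite{UYZ} described the effect of a lisse twist
on $\eps(X,\cF)$. Guignard \cite{Gui} gave an exact product formula for
the determinant character in terms of iterated vanishing cycles.

Our proof proceeds as follows. We consider the $\KTh$-theory of
universally locally acyclic families of sheaves as a presheaf on the
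parameter scheme. The main step is to show that, locally for the
$h$-topology and up to $\Aff^1$-homotopy, it agrees with the
$\KTh$-theory of families with finite support. This gives it a universal
property, which produces a characteristic class compatible with proper
direct images. Test functions then lift the class to $S$.

The idea of deforming a sheaf by Artin--Schreier twists is Laumon's. The
plan of using such deformations to extend a class from finitely supported
sheaves, and of microlocalising afterwards as in \cite{Bei07}, is Abe's,
who carried it out for Grothendieck groups. For spectra there is an
additional obstacle: the monodromy of the nearby cycles prevents a
deformation from extending across infinity. We avoid it by working with
the homotopy sheaves for the $h$-topology, which the results of Hansen
and Scholze \cite{HS} allow us to control. We also replace the iterated
deformations of \cite{AbeII} by a single twist with a generic polynomial.
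No result of \cite{AbeI,AbeII} is used.

\emph{Outline.} Section~\ref{sec:presheaves} gives a criterion for a
presheaf of spectra to be homotopically trivial.
Section~\ref{sec:families} introduces families of perfect complexes. In
Section~\ref{sec:AS} we prove the vanishing result for generic twists and
verify the criterion. The characteristic class is constructed in
Section~\ref{sec:class}, the cycle and the $\eps$-factors in
Section~\ref{sec:eps}. Section~\ref{sec:product} contains the product
formula.

\section{Presheaves of Spectra}\label{sec:presheaves}

We use the language of $\infty$-categories. All functors on sheaves are
derived, $\KK$ is connective $\KTh$-theory, and $\map$ denotes mapping
spectra. Let $\Sch$ be the category of separated $k$-schemes of finite
type, and fix $B\in\Sch$. We extend presheaves on $\Sch/B$ to cofiltered
limits with affine transition maps by taking colimits.

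A valuation ring $R$ is called \emph{a.i.c.}\ (absolutely integrally
closed) if its fraction field is algebraically closed. We write $K$ for
the fraction field and $\kappa$ for the residue field, with the same
decorations as $R$. An \emph{extension} of $R$ is an injective local
homomorphism to another a.i.c.\ valuation ring. As $\Spec R\to B$ runs
through the a.i.c.\ valuation rings over $B$, the functors
$P\mapsto P(R)$ form a conservative family of points for the $h$-topology
\cite{GK}. In particular, a sieve on $T$ is covering if every such
$\Spec R\to T$ factors through it.

\begin{defn}
A presheaf of spectra on $\Sch/B$ is \emph{admissible} if it is a limit
of $\Aff^1$-invariant $h$-sheaves, each of which has no homotopy above
some degree. A presheaf $P$ is \emph{negligible} if $\map(P,H)=0$ for
every admissible $H$.
\end{defn}

Negligible presheaves are closed under shifts and extensions. A presheaf
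whose stalks $P(R)$ all vanish is negligible.

The \emph{Suslin complex} of an abelian presheaf $M$ is
$C_\bullet M(T)=M(T\times\Delta^\bullet)$, where $\Delta^\bullet$ is the
cosimplicial affine space. Its homology presheaves are
$\Aff^1$-invariant, and $M\to C_\bullet M$ induces an equivalence on maps
into any $\Aff^1$-invariant presheaf.

\begin{lem}\label{lem:Postnikov}
Let $P$ be a presheaf of connective spectra and $M_i$ the
$h$-sheafification of $\pi_iP$. If $C_\bullet M_i(T)$ is acyclic for all
$i$ and $T$, then $P$ is negligible.
\end{lem}
\begin{proof}
Let $H$ be an $\Aff^1$-invariant $h$-sheaf with no homotopy above degree
$N$. Then $\map(M_i,H)=\map(C_\bullet M_i,H)=0$. The group
$\pi_{-j}\map(P,H)$ does not change if we replace $P$ by the
$(N+j)$-truncation of its sheafification, and this truncation is a finite
extension of the $M_i[i]$.
\end{proof}

\begin{defn}
An abelian $h$-sheaf $M$ is \emph{valuative} if $M(R)\to M(K)$ is
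bijective for every a.i.c.\ valuation ring $R$ over $B$. In this case we
let
$$
\spe_R\colon M(K)\cong M(R)\to M(\kappa)
$$
be the specialisation map.
\end{defn}

A section of a valuative sheaf is determined by its values at geometric
points. From now on $t$ denotes the coordinate on $\Aff^1\subset\PP^1$.
The next lemma holds over any base field.

\begin{lem}\label{lem:zero}
Let $M$ be valuative and $b\in M(T\times\Aff^1)$. Suppose that
$\spe_R(b)=0$ for every a.i.c.\ valuation ring $R$ over $T\times\PP^1$
with $t\in K\setminus R$. Then $b$ extends to a section over
$T\times\PP^1$ that vanishes on $T\times\{\infty\}$.
\end{lem}
\begin{proof}
For a scheme $Z$ over $T\times\PP^1$, call a section of $M(Z)$
\emph{good} if it restricts to $b$ on $\{t\neq\infty\}$ and to $0$ on
$\{t=\infty\}$. Good sections are unique, so they glue. Since the two
conditions descend to a finite stage of a limit, it suffices to find a
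good section over each a.i.c.\ valuation ring $R$.

This is clear if $\Spec R$ maps into one of the two loci. Otherwise
$u=1/t$ is a nonzero element of the maximal ideal. Let $c\in M(R)$ extend
$b_K$. The ring $R[1/u]$ is a valuation ring with fraction field $K$, so
$c$ agrees with $b$ there. The radical $\mathfrak p$ of $uR$ is prime,
and $h$-sheaves are insensitive to nilpotents. Hence
$$
M(R/u)=M(R/\mathfrak p)=M(\kappa(\mathfrak p)).
$$
The image of $c$ in this group is $\spe_{R_{\mathfrak p}}(b)=0$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $M$ be valuative. Suppose that for each $d$ there are an affine space
$V$ over $k$ and homomorphisms
$\theta\colon M(T)\to M(T\times V\times\Aff^1)$, natural in $T$, with the
following properties.
\begin{enumerate}
\item The restriction of $\theta(a)$ to $t=0$ is the pullback of $a$.
\item Let $\dim T\leq d$, and let $R$ be an a.i.c.\ valuation ring over
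$T\times\Spec k(V)\times\PP^1$ with $t\in K\setminus R$. Then
$\spe_R(\theta(a))=0$ for all $a\in M(T)$.
\end{enumerate}
Then $C_\bullet M(T)$ is acyclic for every $T$.
\end{prop}
\begin{proof}
Represent a homology class by an element $a\in M(T\times\Delta^q)$ whose
faces all vanish, and take $d=\dim T+q$. Since $h$-coverings spread out,
$M$ defines a valuative sheaf over $B_{k(V)}$. Apply Lemma~\ref{lem:zero}
there. We find a dense open $V'\subset V$ and an extension of $\theta(a)$
to
$$
b\in M(T\times\Delta^q\times V'\times\PP^1)
$$
that vanishes at $t=\infty$. The faces of $b$ vanish at every geometric
point, so $b$ is a cycle. The points $0$ and $\infty$ lie on the affine
line $\PP^1\setminus\{-1\}$. By $\Aff^1$-invariance, the class of $a$
dies in the homology of $C_\bullet M(T\times V')$.

If $k$ is infinite, we restrict to a rational point of $V'$. If $k$ is
finite, $V'$ has points over two extensions $k_1,k_2$ of coprime degrees.
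By Galois descent, summing over conjugates defines maps
$C_\bullet M(T_{k_i})\to C_\bullet M(T)$. They show that both degrees
annihilate the class of $a$.
\end{proof}

\section{Perfect Complexes in Families}\label{sec:families}

Until the end of Section~\ref{sec:eps}, $\Lambda$ is a finite
$\cO$-algebra, not necessarily commutative. It has finitely many simple
right modules, and these are vector spaces over the residue field of
$\cO$. We write $\D(W,\Lambda)$ for the stable $\infty$-category of
\emph{perfect} complexes of \'etale sheaves of left $\Lambda$-modules on
$W$, i.\,e.\ of constructible complexes of finite Tor-dimension.

\begin{defn}
For $W\to T$ separated and of finite presentation, let
$\D(W/T,\Lambda)\subset\D(W,\Lambda)$ consist of those $\cF$ for which
$M\otimes_\Lambda\cF$ is universally locally acyclic over $T$ for every
simple right $\Lambda$-module $M$.
\end{defn}

A composition series of $\Lambda$ exhibits $\cF$, as a complex of
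$\cO$-modules, as a finite extension of the complexes
$M\otimes_\Lambda\cF$. So objects of $\D(W/T,\Lambda)$ are themselves
locally acyclic. These categories are preserved by base change in $T$,
\'etale pullback, proper direct image over $T$, and lisse twists. Over a
field, every perfect complex belongs to them. The category
$\D(T/T,\Lambda)$ consists of the locally constant perfect complexes.

\begin{prop}\label{prop:HS}\quad
\begin{enumerate}
\item The functor $T'\mapsto\D(W_{T'}/T',\Lambda)$ turns cofiltered
limits with affine transition maps into colimits.
\item Let $W$ be separated and of finite presentation over an a.i.c.\
valuation ring $R$, and let $j\colon W_K\to W$ be the inclusion. Then
$j^*\colon\D(W/R,\Lambda)\to\D(W_K,\Lambda)$ is an equivalence with
inverse $j_*$.
\end{enumerate}
\end{prop}
\begin{proof}
For a finite field of coefficients these are Proposition~1.8 and
Theorem~1.7 of \cite{HS}. Part (1) follows in general, because perfect
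complexes and their morphisms descend to a finite stage and there are
only finitely many $M$ to consider.

The stalk of $j_*\cF$ at a geometric point $w$ is
$\RG(W_{(w)}\times_RK,\cF)$, where $W_{(w)}$ is the strict localisation.
The scheme $W_{(w)}\times_RK$ is a limit of affine $K$-schemes of finite
type and of dimension at most $\dim W_K$. Hence $j_*$ has finite
cohomological dimension. Resolving $M$ by finite free modules, we get
$M\otimes_\Lambda j_*\cF\simeq j_*(M\otimes_\Lambda\cF)$. By the case of
a field, $j_*\cF$ is therefore constructible, has finite Tor-dimension,
and lies in $\D(W/R,\Lambda)$. For $\cG\in\D(W/R,\Lambda)$, the map
$\cG\to j_*j^*\cG$ becomes an equivalence after tensoring with each $M$,
so it is an equivalence.
\end{proof}

\begin{defn}
In the situation of (2), the functor of \emph{nearby cycles} is
$$
\Psi_R\colon\D(W_K,\Lambda)\to\D(W_\kappa,\Lambda),\qquad
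\cF\mapsto(j_*\cF)|_{W_\kappa}.
$$
\end{defn}

By the uniqueness in (2), nearby cycles commute with extensions of $R$.

\section{On Artin--Schreier Twists}\label{sec:AS}

For a function $\varphi$, let $\cL(\varphi)$ be the Artin--Schreier sheaf
of $\cO$-modules attached to $\varphi$ and the character
$a\mapsto\zeta^a$ of $\FF_p$. We call a polynomial in one variable
\emph{$p$-free} if all exponents occurring in it are prime to $p$.

For the next two statements we fix an a.i.c.\ valuation ring $R_0$ over
$k$, a separated $R_0$-scheme $W$ of finite presentation, a function
$x\colon W\to\Aff^1_{R_0}$, a complex $\cF\in\D(W_{K_0},\Lambda)$, and an
element $t\in K_0\setminus R_0$. Let $R$ be an extension of $R_0$. A
$p$-free polynomial $\varphi\in R[x]$ is called \emph{exceptional} if
$\Psi_R(\cF_K\otimes\cL(t\varphi))$ has a nonzero stalk above the generic
point of $\Aff^1_\kappa$.

\begin{lem}\label{lem:bound}
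There is an integer $r$, independent of $R$, such that the exceptional
polynomials have at most $r$ distinct images in $\kappa[x]$.
\end{lem}
\begin{proof}
The local ring of $\Aff^1_R$ at the generic point of the special fibre is
the ring of the Gauss valuation. Let $O$ be its strict henselisation and
$L$ the fraction field of $O$. Then $O$ is a valuation ring with the same
value group as $R$ and with residue field $\kappa(x)^{\mathrm{sep}}$. In
particular $O\otimes_RK=L$. The value group is divisible, so $L$ has no
tame extensions, and $I=\Aut(\overline L/L)$ is a pro-$p$ group. Form
$O_0\subset L_0\subset\overline L_0$ from $R_0$ in the same way, and
embed them compatibly in $O\subset L\subset\overline L$.

We first define $r$. The integral closure $\overline O_0$ of $O_0$ in
$\overline L_0$ is an a.i.c.\ valuation ring. By
Proposition~\ref{prop:HS}.(2), the pullback of $\cF$ to
$W\times_{\Aff^1}\Spec\overline L_0$ extends to a family over
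$\overline O_0$. By Proposition~\ref{prop:HS}.(1), the extension already
exists over the integral closure $O_0'$ of $O_0$ in a finite extension
$L_0'$ of $L_0$. That is, there is
$$
\cG\in\D(W\times_{\Aff^1}\Spec O_0'/O_0',\Lambda)
$$
whose generic fibre is the pullback of $\cF$. Put $r=[L_0':L_0]$. Let
$L'=LL_0'$ and let $O'$ be the integral closure of $O$ in $L'$. The
subgroup $I'=\Aut(\overline L/L')$ has index at most $r$ in $I$.

Let $w$ be a geometric point of $W_\kappa$ above the generic point of
$\Aff^1_\kappa$. We may regard $A=(W_R)_{(w)}$ as a local $O$-scheme. The
residue extension of $O'/O$ is purely inseparable, so $A\times_OO'$ is a
strict localisation of $W\times_{\Aff^1}\Spec O'$. Local acyclicity gives
an $I'$-equivariant equivalence
$$
\cG_w\simeq N:=\RG(A\times_O\overline L,\cF).
$$
Thus $I'$ acts trivially on $\HF^*(N)$. Let $\lambda_\varphi$ be the
character of $I$ defined by $\cL(t\varphi)$. Since
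$A\times_RK=A\times_OL$ and $I$ is pro-$p$,
$$
\HF^i\bigl(\Psi_R(\cF_K\otimes\cL(t\varphi))_w\bigr)
=(\HF^i(N)\otimes\lambda_\varphi)^I.
$$
Now $\zeta^a-1$ is a unit for $a\neq0$. So this group vanishes unless
$\lambda_\varphi$ is trivial on $I'$, and there are at most $r$ such
characters.

It remains to see that $\lambda_\varphi$ determines the image of
$\varphi$ in $\kappa[x]$. Otherwise there is a $p$-free $\delta\in R[x]$
with nonzero reduction $\bar\delta$ and with $t\delta=g^p-g$ for some
$g\in L$. As $\delta\in O^\times$ and $t\notin O$, the element
$g_1=g/t^{1/p}$ is a unit of $O$, and
$$
\delta=g_1^p-t^{1/p-1}g_1.
$$
Hence $\bar\delta$ is a $p$-th power in $\kappa(x)^{\mathrm{sep}}$ and
has derivative zero. This is impossible for a nonzero $p$-free
polynomial.
\end{proof}

\begin{prop}\label{prop:vanishing}
Let $\varphi\in R[x]$ be $p$-free, and suppose that its reduction does
not lie in $\kappa_0[x]$. Then $x$ takes only finitely many values on the
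support of $\Psi_R(\cF_K\otimes\cL(t\varphi))$.
\end{prop}
\begin{proof}
By constructibility it suffices to show that $\varphi$ is not
exceptional. Let $A$ be the tensor product of $r+1$ copies of $R$ over
$R_0$. It is flat over $R_0$ and embeds in the corresponding tensor power
of $K$ over $K_0$. It also maps onto the tensor power of $\kappa$ over
$\kappa_0$. Both tensor powers are domains, because $K_0$ and $\kappa_0$
are algebraically closed. Choose an a.i.c.\ valuation ring $R'$ that
dominates the localisation of $A$ at the kernel of this surjection.

The $r+1$ maps $R\to R'$ are extensions that agree on $R_0$. The
resulting images of $\varphi$ have pairwise distinct reductions, since
$c\otimes1\neq1\otimes c$ for $c\in\kappa\setminus\kappa_0$. If $\varphi$
were exceptional, all of these images would be exceptional, as nearby
cycles commute with extensions. This contradicts Lemma~\ref{lem:bound}
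for $R'$.
\end{proof}

Let $\D^{\fin}(W/T,\Lambda)\subset\D(W/T,\Lambda)$ consist of the
complexes that have finite support on each geometric fibre. We put
$$
\cK(W/T)=\KK(\D(W/T,\Lambda)),\qquad
\cK^{\fin}(W/T)=\KK(\D^{\fin}(W/T,\Lambda)).
$$

\begin{thm}\label{thm:negligible}
For every morphism $W\to B$ in $\Sch$, the presheaf
$$
Q_W\colon T\mapsto
\operatorname{cofibre}\bigl(\cK^{\fin}(W_T/T)\to\cK(W_T/T)\bigr)
$$
on $\Sch/B$ is negligible.
\end{thm}
\begin{proof}
We begin with a remark on stalks. Consider the condition that a family
has finite support on each fibre, or that a given function takes finitely
many values on the support of each fibre. Both conditions are
constructible on the base. Over a valuation ring, both pass from $\cF$ to
$j_*\cF$, which is supported on the closure of the support of $\cF$.
Hence Proposition~\ref{prop:HS} also holds for the subcategories that
these conditions define.

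Let $Z\subset W$ be closed with complement $U$. Over an algebraically
closed field $K$, the categories $\D(Z_K,\Lambda)$ and $\D(U_K,\Lambda)$
form a semiorthogonal decomposition of $\D(W_K,\Lambda)$, and likewise
with finite supports. By the additivity theorem, $Q_Z\to Q_W\to Q_U$ is a
cofibre sequence on stalks. By noetherian induction we may therefore
assume that $W$ is affine.

Let $x_1,\dotsc,x_n$ generate the coordinate ring of $W$ over $k$. Let
$\D^m(T)\subset\D(W_T/T,\Lambda)$ consist of the complexes such that
$x_1,\dotsc,x_m$ take finitely many values on the support of each
geometric fibre. Then $\D^0$ is the whole category and
$\D^n=\D^{\fin}$. It suffices to show that the cofibre $P$ of
$\KK(\D^m)\to\KK(\D^{m-1})$ is negligible. Let $M$ be the
$h$-sheafification of $\pi_iP$. It is valuative by the first paragraph.
By Lemma~\ref{lem:Postnikov}, we only have to verify the hypotheses of
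Proposition~\ref{prop:criterion}.

Given $d$, put
$$
V=\Spec k[c_1,\dotsc,c_{d+2}],\qquad
\varphi=\sum_{e=1}^{d+2}c_e\,x_m^{ep+1}.
$$
The exact functor $\cF\mapsto\cF\otimes\cL(t\varphi)$ from $\D^{m-1}(T)$
to $\D^{m-1}(T\times V\times\Aff^1)$ preserves $\D^m$ and is natural in
$T$. It induces maps $\theta$ that satisfy (1).

Let $T$, $R$ and $a$ be as in (2). Let $K_0$ be the algebraic closure in
$K$ of the field generated by $t$ and by the residue field of the image
of $\Spec K\to T$. Put $R_0=R\cap K_0$. The map $\Spec R\to T$ factors
through $\Spec R_0$. The transcendence degree of $K_0$ over $k$ is at
most $d+1$, and hence so is that of $\kappa_0$. On the other hand, the
$d+2$ elements $c_e$ are algebraically independent in $\kappa$, because
$R$ contains $k(V)$. So the reduction of $\varphi$ is not defined over
$\kappa_0$. By Proposition~\ref{prop:vanishing}, the functor
$$
\D^{m-1}(K_0)\to\D^{m-1}(\kappa),\qquad
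\cF\mapsto\Psi_R(\cF_K\otimes\cL(t\varphi))
$$
factors through $\D^m(\kappa)$. The induced map $M(K_0)\to M(\kappa)$ is
therefore zero. It sends $a_{K_0}$ to $\spe_R(\theta(a))$, which proves
(2).
\end{proof}

\section{The Characteristic Class}\label{sec:class}

\begin{defn}
The objects of the $(2,1)$-category $\Biv$ are the morphisms $W\to T$ in
$\Sch$, written $W/T$. A morphism from $W/T$ to $W'/T'$ consists of a map
$T'\to T$ and a diagram
$$
W_{T'}\xleftarrow{\ u\ }U\xrightarrow{\ h\ }W'
$$
in $\Sch/T'$, with $u$ \'etale and $h$ proper. Composition is by fibre
product. We put $\pt=\Spec k/\Spec k$.

A \emph{theory} is a functor $H$ from $\Biv$ to spectra such that
restriction gives $H(W_1\amalg W_2/T)\simeq H(W_1/T)\times H(W_2/T)$. It
is \emph{admissible} if, for every $W/T$, the presheaf
$H_{W/T}\colon T'\mapsto H(W_{T'}/T')$ on $\Sch/T$ is admissible.
\end{defn}

\begin{exmpl}
The functors $\cK$ and $\cK^{\fin}$ are theories. A morphism acts by base
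change followed by $h_*u^*$.
\end{exmpl}

\begin{exmpl}\label{exmpl:H}
Call an \'etale hypersheaf of spectra \emph{complete} if it is a product
of $r$-complete hypersheaves over the primes $r\neq p$. By Bachmann's
rigidity theorem \cite{Bac}, complete sheaves are the same as completed
\'etale motivic spectra. They therefore admit the six operations, with
base change, localisation and homotopy invariance.

Let $\hK_T$ be the completion of the constant sheaf $\KK(\Lambda)$ on
$T$. Postnikov towers converge, so $\hK_T$ is the limit of the constant
sheaves $E=\tau_{\leq N}(\KK(\Lambda)/m)$, with $m$ prime to $p$. The
group $\KTh_0(\Lambda)$ is free of finite rank and the higher
$\KTh$-groups are finite \cite[IV.1.16]{Wei}. So each $E$ has finitely
many nonzero homotopy groups, all finite of order prime to $p$.

For $g\colon W\to T$ put
$$
\cH(W/T)=\Gamma(W,g^!\hK_T)=\map(g_!\mathbf 1,\hK_T).
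$$
The sheaf $g_!\mathbf 1$ commutes with base change, is covariant for
\'etale maps and is contravariant for proper maps. Hence $\cH$ is a
theory; for the coherence of these operations see \cite{AbeBiv,CLL}. We
have $\cH(T/T)=\Gamma(T,\hK)$, and for closed $Z\subset W$ there is a
fibre sequence
\begin{equation}\label{eq:loc}
\cH(Z/T)\to\cH(W/T)\to\cH((W\setminus Z)/T).
\end{equation}

The theory $\cH$ is admissible. Indeed, $g_!\mathbf 1$ is generated under
colimits and shifts by sheaves represented by \'etale $T$-schemes $U$. So
$\cH_{W/T}$ is obtained by limits and shifts from the presheaves
$T'\mapsto\Gamma(U\times_TT',E)$. These are bounded above and
$\Aff^1$-invariant, and they are $h$-sheaves by cohomological descent.
\end{exmpl}

Constant complexes define a map $\KK(\Lambda)\to\cK(\pt)$. We show that
it makes $\cK$ universal among admissible theories.

\begin{thm}\label{thm:universal}
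For every admissible theory $H$, evaluation at $\pt$ gives an equivalence
$$
\Nat(\cK,H)\simeq\map(\KK(\Lambda),H(\pt)).
$$
\end{thm}

The proof needs two lemmas.

\begin{lem}\label{lem:orth}
Let $Q$ be a functor from $\Biv$ to spectra such that every $Q_{W/T}$ is
negligible. Then $\Nat(Q,H)=0$ for every admissible theory $H$.
\end{lem}
\begin{proof}
Consider the cocartesian fibration over $\Biv$ whose fibre over $W/T$ is
the category of presheaves of spectra on $\Sch/T$. The presheaves
$Q_{W/T}$ and $H_{W/T}$ form two sections of it. The spectrum of maps
between these sections is the limit, over the twisted arrows
$W/T\to W'/T'$, of the spectra $\map(Q_{W_{T'}/T'},H_{W'/T'})$. All of
these vanish. Evaluation at final objects exhibits $\Nat(Q,H)$ as a
retract of this limit.
\end{proof}

Let $\cZ(W/T)$ be the groupoid of morphisms $\pt\to W/T$. Its objects are
the finite $W$-schemes that are \'etale over $T$. Let $\cZ^{\gp}(W/T)$ be
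the spectrum obtained by group completion with respect to disjoint union.

\begin{lem}\label{lem:Yoneda}
For every theory $H$ and every spectrum $A$, we have
$\Nat(\cZ^{\gp}\otimes A,H)\simeq\map(A,H(\pt))$.
\end{lem}
\begin{proof}
Replacing $H$ by $\map(A,H)$, we may assume that $A$ is the sphere
spectrum. The $\Gamma$-space of $\cZ$ sends a finite pointed set $I_+$ to
$\cZ^I$, and $\cZ^I$ is corepresented by $\coprod_I\Spec k$ over
$\Spec k$. By the Yoneda lemma and the additivity of $H$,
$$
\Nat(\Sigma^\infty\cZ^I,H)\simeq H(\pt)^I,
$$
naturally in $I_+$. By Segal's construction \cite{Seg}, $\cZ^{\gp}$ is
the colimit of the spectra $\Sigma^{-n}\Sigma^\infty\cZ(S^n)$, where
$\cZ(S^n)$ is the realisation of the $\Gamma$-space on the simplicial
sphere. Hence
$\Nat(\cZ^{\gp},H)\simeq\varprojlim_n\Sigma^n\Omega^nH(\pt)=H(\pt)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
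By Lemma~\ref{lem:Yoneda}, the map $\KK(\Lambda)\to\cK^{\fin}(\pt)$
extends to a transformation
$$
\alpha\colon\cZ^{\gp}\otimes\KK(\Lambda)\to\cK^{\fin}.
$$
We claim that $\alpha_{W/T}$ is an equivalence on the stalk at each
a.i.c.\ valuation ring $R$.

A separated \'etale $R$-scheme of finite presentation is a finite
disjoint union of nonempty quasi-compact open subsets of $\Spec R$. A
finite $R$-map from such a subset to $W_R$ is a closed immersion, onto
the closure of a point of $W(K)$. Every $K$-point arises in this way:
extend it to a section of a compactification of $W_R$ and take the
preimage of $W_R$. So $\cZ(W_R/R)$ is the groupoid of finite sets over
$W(K)$. By the Barratt--Priddy--Quillen theorem \cite{Seg}, the source of
$\alpha$ has stalk $\bigoplus_{w\in W(K)}\KK(\Lambda)$. The target has
stalk $\cK^{\fin}(W_K/K)$, which is the same sum, and $\alpha$ is $w_*$
on the summand indexed by $w$. This proves the claim.

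By Theorem~\ref{thm:negligible}, the cofibre of
$\cZ^{\gp}\otimes\KK(\Lambda)\to\cK$ now satisfies the hypothesis of
Lemma~\ref{lem:orth}. We conclude with Lemma~\ref{lem:Yoneda}.
\end{proof}

\begin{defn}
The \emph{characteristic class} $\chi\colon\cK\to\cH$ is the
transformation that corresponds to the canonical map
$\KK(\Lambda)\to\Gamma(k,\hK)$. For a locally constant perfect complex
$\cG$ on $T$ we write $[\cG]=\chi_{T/T}(\cG)\in\Gamma(T,\hK)$.
\end{defn}

By construction, $\chi$ commutes coherently with base change, \'etale
pullback and proper direct image. The class $[\cG]$ is the usual one.
Indeed, the constant presheaf $\KK(\Lambda)$ maps to $U\mapsto\cK(U/U)$
by an equivalence on \'etale stalks, so $\chi_{T/T}$ is the map to the
completed sheafification. In particular, for $a\colon X\to\Spec k$ proper,
\begin{equation}\label{eq:degree}
a_*\chi(\cF)\simeq[\RG(\overline X,\cF)]\quad\text{in }\Gamma(k,\hK).
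\end{equation}
Here and below, a formula in a variable $\cF$ stands for a homotopy
between morphisms out of the $\KTh$-theory spectrum of the category in
which $\cF$ varies.

We note an \'etale analogue of the index theorem of Dwyer, Weiss and
Williams \cite{DWW}.

\begin{cor}
Let $g\colon W\to T$ be smooth and proper. There is a morphism
$\tau_g\colon\Gamma(W,\hK)\to\Gamma(T,\hK)$ such that
$[g_*\cG]\simeq\tau_g[\cG]$ for locally constant perfect complexes $\cG$.
\end{cor}
\begin{proof}
For $U$ \'etale over $W$, the maps
$\cK(U/U)\to\cK(U/T)\to\Gamma(U,g^!\hK_T)$ form a map from a presheaf to
a complete sheaf. It factors through $\hK_W$. Take global sections and
compose with $g_*\colon\cH(W/T)\to\cH(T/T)$.
\end{proof}

\section{Characteristic Cycles and $\eps$-Factors}\label{sec:eps}

Let $a\colon X\to\Spec k$ be smooth and $S\subset T^*X$ closed and
conical. Put $\Omega=T^*X\setminus S$ and $\omega_X=a^!\hK$. We also
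write $\omega_X$ for its pullback to any $X$-scheme. By homotopy
invariance there is a fibre sequence
\begin{equation}\label{eq:support}
\Gamma_S(T^*X,\omega_X)\to\Gamma(X,\omega_X)\to\Gamma(\Omega,\omega_X).
\end{equation}
If $W\to X\times T$ is \'etale, then
$\cH(W/T)\simeq\Gamma(W,\omega_X)$ naturally, because $a^!$ commutes with
base change for smooth $a$.

Let $\D_S(X,\Lambda)$ consist of those $\cF$ for which
$M\otimes_\Lambda\cF$ is micro-supported on $S$, in the sense of
\cite{Bei16}, for every simple $M$. We use the definition in the
following form. Let $X\xleftarrow{u}U\xrightarrow{f}U'$ be maps of smooth
schemes, with $u$ smooth. Suppose that no nonzero covector on $U'$ pulls
back to the pullback of a covector in $S$. Then $u^*\cF$ lies in
$\D(U/U',\Lambda)$. Here local acyclicity is automatically universal, by
a theorem of Gabber \cite[Corollary~6.6]{LZ}.

\begin{defn}
A \emph{test family} $(W/T,\varphi)$ consists of a smooth $T\in\Sch$, an
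\'etale map $W\to X\times T$ in $\Sch$, and a function $\varphi$ on $W$
whose relative differential $d\varphi\colon W\to T^*X$ takes values in
$\Omega$. A morphism of test families is a pair of compatible maps
$W'\to W$, $T'\to T$ that respects the maps to $X$ and the functions. We
denote this category by $\Test$.
\end{defn}

Put $\square=\PP^1\setminus\{-1\}$ and
$\square^\circ=\square\setminus\{\infty\}$. For a complex $\cF$ on $X$
and a function $\varphi$ on an $X$-scheme $W$, let $\cF_\varphi$ be the
extension by zero of $\cF\otimes\cL(t\varphi)$ from
$W\times\square^\circ$ to $W\times\square$.

\begin{lem}\label{lem:acyclic}
If $\cF\in\D_S(X,\Lambda)$ and $(W/T,\varphi)$ is a test family, then
$\cF_\varphi$ lies in $\D(W\times\square/T\times\square,\Lambda)$.
\end{lem}
\begin{proof}
After tensoring with a simple module we may assume that $\Lambda$ is a
field. Consider $f=(\varphi,\mathrm{pr})\colon W\to\Aff^1\times T$, and
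let $x$ be the coordinate on $\Aff^1$. Suppose that a covector
$\lambda\,dx+\tau$ pulls back to the pullback of a covector in $S$. Then
$\lambda\,d\varphi\in S$, so $\lambda=0$, and then $\tau=0$. Hence $\cF$
is universally locally acyclic for $f$, and so for
$f\times\mathrm{id}_\square$.

The extension by zero $\cG$ of $\cL(tx)$ to
$\Aff^1\times T\times\square$ is universally locally acyclic over
$T\times\square$ \cite[1.3.1.2]{Lau}. By the transitivity of local
acyclicity \cite[\S2]{Ill}, so is
$\cF\otimes(f\times\mathrm{id})^*\cG=\cF_\varphi$.
\end{proof}

We obtain morphisms
$$
\KK(\D_S(X,\Lambda))\to\Gamma(W\times\square,\omega_X),\qquad
\cF\mapsto\chi(\cF_\varphi),
$$
natural in the test family. The restriction to $t=\infty$ factors through
the $\KTh$-theory of the zero category, so it has a tautological
null-homotopy. Since $\square\cong\Aff^1$, restriction to $t=\infty$ is
an equivalence. Hence this null-homotopy extends uniquely to a
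null-homotopy $N_\varphi$ of $\chi(\cF_\varphi)$. At $t=0$ we get a
null-homotopy
$$
n_\varphi\colon\chi(\cF)|_W\simeq0\quad\text{in }\Gamma(W,\omega_X),
$$
again natural in the test family. The next lemma glues these
null-homotopies.

\begin{lem}\label{lem:test}
The maps $d\varphi$ induce an equivalence
$$
\Gamma(\Omega,\omega_X)\simeq
\varprojlim_{(W/T,\varphi)\in\Test}\Gamma(W,\omega_X).
$$
\end{lem}
\begin{proof}
We work with presheaves of spaces on the category of smooth $k$-schemes
with a map to $\Omega$. Let $\Phi$ be the colimit over $\Test$ of the
presheaves represented by $d\varphi\colon W\to\Omega$. It suffices to
show that $\Phi\to\Omega$ induces an equivalence on maps into every
$\Aff^1$-invariant Zariski sheaf.

Let $\xi\colon U\to\Omega$ be an object. Then $\Phi(U)$ is the
classifying space of the category of test families equipped with an
$\Omega$-map $U\to W$. Base change along $U\to T$ deforms this category
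onto the full subcategory where $T=U$ and $U\to W$ is a section. An
object of this subcategory is an \'etale neighbourhood of the graph of
$U\to X$ in $X\times U$, with a function whose relative differential
along the graph is $\xi$. The condition $d\varphi(W)\subset\Omega$ can
always be achieved by shrinking $W$. \'Etale neighbourhoods are
cofiltered. So $\Phi(U)$ is discrete, and is the set of germs of such
functions along the graph.

Suppose that $U$ is affine and maps to an affine open subset of $X$. Then
$\xi=\sum b_i\,df_i$ for functions $b_i$ on $U$ and $f_i$ on that subset,
and $\sum b_if_i\in\Phi(U)$. So the objects $U$ with
$\Phi(U)\neq\emptyset$ form a Zariski covering sieve. Given
$\varphi_0\in\Phi(U)$, the homotopy
$(\varphi,s)\mapsto s\varphi+(1-s)\varphi_0$ shows that
$\Phi\times_\Omega U\to U$ is an $\Aff^1$-homotopy equivalence. Taking
the colimit over the sieve proves the lemma.
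\end{proof}

Thus there is a null-homotopy $n$ of $\chi(\cF)|_\Omega$ with natural
identifications $(d\varphi)^*n\simeq n_\varphi$, and it is unique up to a
contractible choice.

\begin{defn}
The \emph{characteristic cycle}
$$
\CC\colon\KK(\D_S(X,\Lambda))\to\Gamma_S(T^*X,\omega_X)
$$
is the lift of $\chi$ along \eqref{eq:support} that is defined by $n$.
\end{defn}

A test family for an \'etale $X$-scheme, or for a larger set $S$, is also
one for $(X,S)$, with the same $n_\varphi$. Hence $\CC$ commutes with
\'etale pullback and with enlarging $S$.

\begin{defn}
Let $Y\subset X$ be closed and proper over $k$, and let
$\nu\colon X\setminus Y\to\Omega$ be a $1$-form. The null-homotopy
$\nu^*n$ lifts $\chi(\cF)$ along \eqref{eq:loc} to $\cH(Y/k)$. The direct
image of this lift under $Y\to\Spec k$ is the \emph{$\eps$-factor}
$$
\eps_{\nu,Y}\colon\KK(\D_S(X,\Lambda))\to\Gamma(k,\hK).
$$
\end{defn}

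If $u\colon X'\to X$ is \'etale and $u^{-1}(Y)\cong Y$, the compatibility
with \'etale pullback gives
\begin{equation}\label{eq:local}
\eps_{\nu,Y}(\cF)\simeq\eps_{u^*\nu,Y}(u^*\cF).
\end{equation}
If $Y=\coprod_\alpha Y_\alpha$ with $Y_\alpha$ closed, we form
$\eps_{\nu,Y_\alpha}$ on the complement of the other $Y_\beta$.

Finally, let $\Lambda$ be an adic $\cO$-algebra with radical $J$. The
rings $\Lambda_n=\Lambda/J^n$ all have the same simple modules, so
extension of scalars preserves the categories considered above. A map
between the towers $(\cK_{\Lambda_n})$ and $(\cH_{\Lambda_n})$ is a point
of the limit over $n\geq m$ of $\Nat(\cK_{\Lambda_n},\cH_{\Lambda_m})$.
By Theorem~\ref{thm:universal}, the classes $\chi$ assemble to such a
map. The constructions of this section are then compatible with the
tower. We define the categories of sheaves over $\Lambda$, and the
spectra with coefficients in $\hK$ or $\omega_X$, as the limits over $n$.
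Composing with the map from the $\KTh$-theory of a limit to the limit of
the $\KTh$-theories, we obtain $\chi$, $\CC$ and $\eps_{\nu,Y}$ for
$\Lambda$. The perfect complexes of adic sheaves of \cite{Wit} give
objects of $\D(X,\Lambda)$.

\section{The product formula}\label{sec:product}

In this section $\Lambda$ is any adic $\cO$-algebra. All homotopies below
are natural in the coefficient ring, so in the proofs we may take
$\Lambda$ to be finite.

Let $h\colon X\to X'$ be a proper map of smooth schemes. Consider
$$
T^*X\xleftarrow{\ dh\ }X\times_{X'}T^*X'\xrightarrow{\ q\ }T^*X',
$$
and put $S'=q(dh^{-1}S)$ and $\Omega'=T^*X'\setminus S'$. Then $h_*$ maps
$\D_S(X,\Lambda)$ to $\D_{S'}(X',\Lambda)$ \cite[Lemma~2.2]{Bei16}.
Proper base change and the counit $h_*\omega_X\to\omega_{X'}$ give maps
$$
h_*\colon\Gamma(X\times_{X'}U,\omega_X)\to\Gamma(U,\omega_{X'}),
$$
natural in the $X'$-scheme $U$. Taking $U=T^*X'$ and $U=\Omega'$, we see
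that $h_*\circ dh^*$ induces
$$
h_\circ\colon\Gamma_S(T^*X,\omega_X)\to\Gamma_{S'}(T^*X',\omega_{X'}).
$$
For $X'=\Spec k$, this is restriction to the zero section followed by
integration over $X$. This is the intersection with the zero section in
Theorem~\ref{thm:intro}.

\begin{thm}[Direct image and product formula]\label{thm:main}
There are canonical homotopies of morphisms out of
$\KK(\D_S(X,\Lambda))$ as follows.
\begin{enumerate}
\item $h_\circ\CC(\cF)\simeq\CC(h_*\cF)$ for every proper map
$h\colon X\to X'$ of smooth schemes.
\item If $a\colon X\to\Spec k$ is proper, $Y=\coprod_\alpha Y_\alpha$ is
closed, and $\nu$ is a $1$-form on $X\setminus Y$ that does not meet $S$,
then
$$
[\RG(\overline X,\cF)]\simeq a_\circ\CC(\cF)\simeq
\sum_\alpha\eps_{\nu,Y_\alpha}(\cF).
$$
\end{enumerate}
\end{thm}
\begin{proof}
We know that $h_*\chi(\cF)\simeq\chi(h_*\cF)$. For (1) we have to
identify two null-homotopies of this class over $\Omega'$, namely
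$h_*dh^*n(\cF)$ and $n(h_*\cF)$. By Lemma~\ref{lem:test}, it suffices to
do so after pullback to each test family $(W'/T,\varphi')$ for $(X',S')$,
naturally in the family.

Put $W=X\times_{X'}W'$ and $\varphi=\varphi'\circ h$. Then
$d\varphi=dh\circ d\varphi'$, so $(W/T,\varphi)$ is a test family for
$(X,S)$. The first null-homotopy pulls back to $h_*n_\varphi(\cF)$ and
the second to $n_{\varphi'}(h_*\cF)$. Proper base change and the
projection formula give a natural equivalence
$$
h_*(\cF_\varphi)\simeq(h_*\cF)_{\varphi'}
$$
on $W'\times\square$. As $\chi$ commutes with $h_*$, it identifies the
tautological null-homotopies at $t=\infty$. It therefore identifies
$h_*N_\varphi$ with $N_{\varphi'}$. Restriction to $t=0$ proves (1).

In (2), both $a_\circ\CC(\cF)$ and $\eps_{\nu,Y}(\cF)$ are obtained by
applying $a_*$ to a lift of $\chi(\cF)$ after forgetting supports. By
\eqref{eq:degree}, both are $[\RG(\overline X,\cF)]$. Finally
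$\cH(Y/k)=\bigoplus_\alpha\cH(Y_\alpha/k)$, and the projection to the
summand $\alpha$ is restriction to the complement of the other $Y_\beta$.
Hence $\eps_{\nu,Y}\simeq\sum_\alpha\eps_{\nu,Y_\alpha}$.
\end{proof}

Together with \eqref{eq:local}, this proves Theorem~\ref{thm:intro}.

Next we compute the local factor of an exact form. Let $y\in X(k)$, and
let $f$ be a function on $X$ such that $df$ does not meet $S$ outside
$y$. Let $O$ be the henselisation of $\PP^1$ at $\infty$, with generic
point $\eta=\Spec L$. Let $\Psi_y(\cF)$ be the stalk at $y$ of the nearby
cycles of $\cF\otimes\cL(tf)$ at $t=\infty$. With its Galois action, it
is a perfect complex on $\eta$.

The function $1+t$ identifies $\square^\circ$ with $\mathbb G_m$. So
$\eta\to\square^\circ$ induces an isomorphism on cohomology with finite
constant coefficients of order prime to $p$. Define
$$
\rho\colon\Gamma(\eta,\hK)\simeq\Gamma(\square^\circ,\hK)
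\xrightarrow{\ t=0\ }\Gamma(k,\hK).
$$

\begin{prop}\label{prop:Milnor}
We have $\eps_{df,y}(\cF)\simeq\rho[\Psi_y(\cF)]$.
\end{prop}
\begin{proof}
Put $U=X\setminus\{y\}$. The complex $\cF_f$ is universally locally
acyclic over $\square$ on $X\times\square^\circ$ and on
$U\times\square$. By \eqref{eq:loc}, its class on $X\times\square^\circ$
and the null-homotopy $N_f$ on $U\times\square^\circ$ define a point
$c\in\Gamma(\square^\circ,\hK)$. Its value at $t=0$ is
$\eps_{df,y}(\cF)$, since $(df)^*n\simeq n_f$. We must show that
$c|_\eta\simeq[\Psi_y(\cF)]$.

We extend $\cH$ to bases that are cofiltered limits by first taking the
colimit for each coefficient spectrum $E$ of Example~\ref{exmpl:H}, and
then the limit over $E$. The sequence \eqref{eq:loc} persists, and $\chi$
extends by Proposition~\ref{prop:HS}.(1).

Let $\overline O$ be the integral closure of $O$ in $\overline L$, and
put $G=\Aut(\overline L/L)$. The action of this profinite group defines a
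simplicial scheme $T_\bullet=G^\bullet\times\Spec\overline O$ over
$\square$. Write $\eta_\bullet$ for its generic fibre and $s_\bullet$ for
its reduced special fibre. In each degree, these three schemes have the
same locally constant complexes and the same cohomology with coefficients
in $\hK$. In the limit over the degrees we obtain those of $\eta$.

By Proposition~\ref{prop:HS}, the pullback of $\cF_f$ to
$X\times\eta_\bullet$ extends uniquely to a family $\cG$ over
$T_\bullet$. By uniqueness, $\cG$ agrees with $\cF_f$ on
$U\times T_\bullet$. So $\chi(\cG)$ and the pullback of $N_f$ define a
point $c'\in\varprojlim\Gamma(T_\bullet,\hK)$ that restricts to $c|_\eta$
on $\eta_\bullet$. On $X\times s_\bullet$ the family $\cG$ is
$y_*\Psi_y(\cF)$, and $N_f$ is the tautological null-homotopy, because
$s_\bullet$ maps to $\infty$. As $\chi$ commutes with $y_*$, the
restriction of $c'$ to $s_\bullet$ is $[\Psi_y(\cF)]$.
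\end{proof}

\begin{rem}
Let $X$ be a curve, $f$ a uniformiser at $y$, and $\cF$ the extension by
zero of a local system on $X\setminus\{y\}$. Then $\Psi_y(\cF)[1]$ is by
definition the local Fourier transform of \cite[2.4.2.3]{Lau}. Over a
finite field, $\rho$ evaluates a character of $G$ of order prime to $p$
at a uniformiser. Proposition~\ref{prop:Milnor} is thus the counterpart
of Laumon's formula \cite[3.5.1.1]{Lau}, which expresses the classical
local constant through the determinant of this transform at a
uniformiser.
\end{rem}

Let now $k=\FF$ be finite. For proper $X$ put
$$
\eps(X,\cF)=\bigl[\RG(\overline X,\cF)\xrightarrow{-\Frob_\FF}
\RG(\overline X,\cF)\bigr]^{-1}\in\KTh_1(\Lambda).
$$
By \cite{Wit}, the $L$-function of $\cF$ in the variable $z$ is the
inverse of the class of $1-\Frob_\FF z$. In view of
$1-\Frob_\FF z=-\Frob_\FF z\,(1-\Frob_\FF^{-1}z^{-1})$, the class
$\eps(X,\cF)$ is the constant that appears on replacing $z$ by $z^{-1}$.

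The group $\KTh_1(\Lambda)=\varprojlim_n\KTh_1(\Lambda/J^n)$ is profinite
\cite[\S1.5]{FK}. Let $\KTh_1(\Lambda)'$ be its quotient by the Sylow
$p$-subgroup. Since $1+J$ is pro-$\ell$, this subgroup injects into the
finite group $\KTh_1(\Lambda/J)$.

For $E$ as in Example~\ref{exmpl:H}, restriction to the group generated
by $\Frob_\FF$ identifies $\Gamma(\FF,E)$ with the free loop spectrum of
$E$. We obtain a homomorphism
$$
\pi_0\Gamma(\FF,\hK)\to
\Bigl(\KTh_0(\Lambda/J)\otimes\prod_{r\neq p}\Int_r\Bigr)
\times\KTh_1(\Lambda)'.
$$
It sends the class of a perfect complex $P$ on $\Spec\FF$ to the pair
formed by its Euler characteristic and the class of $\Frob_\FF$. The
class of $-1$ on $P$ depends additively on the first entry and has order
at most $2$. So there is a homomorphism
$$
\delta\colon\pi_0\Gamma(\FF,\hK)\to\KTh_1(\Lambda)',\qquad
\delta[P]=[-\Frob_\FF\colon P\to P]^{-1}.
$$
Applying it to Theorem~\ref{thm:main}.(2) gives the following.

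\begin{cor}\label{cor:finite}
Let $X$ be smooth and proper over $\FF$, let $\Lambda$ be an adic
$\cO$-algebra, and let $\cF\in\D_S(X,\Lambda)$. If $\nu$ is a $1$-form on
$X\setminus\coprod_\alpha Y_\alpha$ that does not meet $S$, then
$$
\eps(X,\cF)=\prod_\alpha\delta\bigl(\eps_{\nu,Y_\alpha}(\cF)\bigr)
\quad\text{in }\KTh_1(\Lambda)'.
$$
\end{cor}

\begin{rem}\label{rem:p}
A cycle on $T^*X$ with homotopy invariant coefficients cannot recover the
$p$-part of the classical local constants. On a curve, let $b$ be a
function with $b(y)=1$. The forms $(1-s+sb)\nu$ join $\nu$ to $b\nu$ near
$y$, so such a cycle gives both forms the same local factor at $y$. The
classical constant of a character $\vartheta$, however, is multiplied by
$\vartheta(b)$. If $\vartheta$ is wildly ramified, this can be a
nontrivial root of unity of $p$-power order. We leave open whether the
factorisation in Theorem~\ref{thm:intro}.(2) can be extended to the
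$p$-part by other means.
\end{rem}

\end{document}
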